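\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Order}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\bias}{bias}

\title[Diophantine stability in Artin--Schreier extensions]
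{Diophantine stability of ordinary abelian varieties in Artin--Schreier extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an ordinary abelian variety over a global function field
of odd characteristic $p$ acquires no new points
in almost all cyclic extensions of degree $p$,
and that almost all of its twists by characters of order $p$
have non-zero central $L$-value.
There is no condition on the dimension, the monodromy, the bad fibers
or the size of the constant field.
We deduce that every non-trivial finite $p$-group is the Galois group of
infinitely many extensions in which the variety acquires no new points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mazur--Rubin \cite{MR18} call a variety $Y$ over a field $K$
diophantine-stable for an extension $L/K$ if $Y(L) = Y(K)$.
Over a number field, and under mild hypotheses,
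they show that a simple abelian variety is diophantine-stable
for infinitely many cyclic extensions of degree $\ell$,
for all $\ell$ in a set of primes of positive density.
One expects stability for almost all cyclic extensions of any given odd prime degree.
For elliptic curves over $\Q$, this is a weak form of a conjecture of
David--Fearnley--Kisilevsky \cite{DFK07} on the vanishing of twisted $L$-values.
We will prove it over function fields for all ordinary abelian varieties,
in the wildly ramified case where the degree is the characteristic.

Let $X$ be a smooth projective geometrically connected curve over $\F_q$,
where $q$ is a power of an odd prime $p$.
Let $K$ be its function field and $G_K = \Gal(K^{\sep}/K)$.
A \emph{character} means a continuous homomorphism to $\F_p$.
Let $\mathcal{F}_n$ be the finite set of characters of $G_K$
whose conductor has degree at most $n$.
A property holds for \emph{almost all} $\chi$
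if its proportion in $\mathcal{F}_n$ tends to $1$.
Let $K_{\chi}$ be the field cut out by $\chi$.
Its discriminant is the $(p-1)$-th power of the conductor,
so ordering by discriminant gives the same notion.

Let $A$ be an abelian variety over $K$.
It is \emph{ordinary} if $A(\overline{K})[p]$ has order $p^{\dim A}$.
Fix a primitive $p$-th root of unity $\zeta$.
Let $A_{\chi}$ be the twist of $A \otimes \Z[\zeta]$ by $\zeta^{\chi}$
and $L(A, \chi, s)$ the $L$-function of $A$ twisted by $\zeta^{\chi}$.
For $\chi \ne 0$, the Weil restriction $\Res_{K_{\chi}/K} A$ is isogenous to
$A \times A_{\chi}$, and $L(A_{\chi}, s) = \prod_{a=1}^{p-1} L(A, a\chi, s)$.
Here is our main result:

\begin{theorem} \label{main}
Assume that $A$ is ordinary. Then the following hold for almost all $\chi$.
\begin{enumerate}
\item \label{main1} The Selmer group $\Sel_{p^{\infty}}(A_{\chi}/K)$ is finite.
\item \label{main2} $L(A, \chi, 1) \ne 0$.
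\item \label{main3} $A(K_{\chi}) = A(K)$.
\end{enumerate}
\end{theorem}

The assumption concerns only the generic fiber.
It holds for every non-isotrivial elliptic curve
and is preserved by products and separable Weil restrictions.
The variety $A$ may have rational $p$-torsion, extra endomorphisms,
isotrivial factors and arbitrary bad fibers.

\begin{corollary} \label{cor}
Assume that $A$ is ordinary.
\begin{enumerate}
\item \label{cor1}
If $Y$ is a subvariety of a torsor under $A$,
then $Y(K_{\chi}) = Y(K)$ for almost all $\chi$.
This applies to every smooth projective curve of positive genus with ordinary Jacobian.
\item \label{cor2}
Let $\Gamma \ne 1$ be a finite $p$-group and $\Sigma_0$ a finite set of places of $K$.
There are infinitely many Galois extensions $F/K$ with group $\Gamma$,
completely split at $\Sigma_0$, such that $A(F) = A(K)$.
\end{enumerate}
\end{corollary}

The closest earlier method is that of Smith \cite{Smi22},
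who controls $\ell^{\infty}$-Selmer groups in twist families of degree $\ell$
over number fields, one power of $\zeta_{\ell} - 1$ at a time.
Over $\Q$, see also Kriz--Nordentoft \cite{KN23} and Fischer--Nordentoft \cite{FN26}.
Over function fields, Ellenberg--Landesman \cite{EL23} treat quadratic twists
of abelian varieties for large odd $q$,
Koymans--Pagano--Shusterman \cite{KPS26} treat quadratic Dirichlet $L$-functions
with $q$ fixed, and \cite{CDLL22} studies the vanishing of twists of elliptic curves
by Dirichlet characters of odd prime order.
For Artin--Schreier extensions there are growth results:
Pries--Ulmer \cite{PU16} find large ranks in extensions $z^{p^m} - z = f$,
and \v{C}esnavi\v{c}ius \cite{Ces17} finds unbounded $p$-Selmer groups
in extensions of degree $p$.

We outline the proof.
We group the characters into cosets of a space $V$ of Artin--Schreier characters
with simple poles at a few places of large degree.
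On each coset, the Selmer groups are computed by one matrix over a group ring
(Proposition \ref{matrix}).
Modulo $(\zeta-1)^{k+1}$, this matrix is a polynomial function of degree $k$ on $V$.
Its leading form is a height pairing,
given by a $\mu_p$-torsor on a covering of $X$ (Proposition \ref{height}).
A commutator calculation shows that this torsor is non-trivial
unless a certain symmetry holds (Proposition \ref{comm}).
A non-trivial infinitesimal torsor stays non-trivial over any separable extension,
and so over each completion
(Ghosh--Ray--Suzuki \cite[Proposition 2.1]{GRS24}; see also \cite{GAT12}, \cite{DH19}).
We need a quantitative form of this fact:
at most places, the torsor is non-trivial already to first order
(Proposition \ref{rare}).
It follows that the successive digits of the matrix are random enough to kill the kernel.

The level-by-level strategy is Smith's.
Interpolation over the group ring of a large elementary abelian $p$-group
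is used in \cite{KN23}.
Selmer complexes with Greenberg's local conditions
and heights as Bockstein maps are taken from Nekov\'a\v{r} \cite{Nek06},
and the positive correlation of multilinear conditions from Lovett \cite{Lov19}.

From now on $A$ is ordinary.
Set $d = 2\dim A$, $O = \Z_p[\zeta]$ and $\pi = \zeta - 1$.
Cohomology is fppf cohomology,
defined by derived limits for inverse systems of finite group schemes.
Cohomology with compact support is formed with completions as in \cite{DH19}.
The Cartier dual of $N$ is $N^D$.
We use the following results of Kato--Trihan \cite[Main Theorem and Section 3.5]{KT03}
for an abelian variety over a global function field:
the corank of the $p^{\infty}$-Selmer group is at most the analytic rank,
and the analytic rank is zero if this group is finite.

\section{Preliminaries on ordinary group schemes}

A finite commutative $p$-primary group scheme $N$ over $K$ is \emph{ordinary}
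if it is an extension of an \'etale group $N^+$ by a multiplicative group $N^-$.
We regard $N^+$ and $N^-$ as $G_K$-modules,
the latter through $\Hom(\Z_p(1), N^-)$.
Set
\[
	\Delta = \Hom(K^{\sep\times}, \Z_p), \qquad
	\G = \Delta \rtimes (G_K \times \{\pm 1\}),
\]
where $-1$ acts on the profinite group $\Delta$ by inversion.

\begin{proposition} \label{dict}
There is an exact fully faithful functor $N \mapsto N^+ \oplus N^-$
from ordinary group schemes over $K$ to finite $\G$-modules.
Its essential image is closed under subquotients.
\end{proposition}

\begin{proof}
There are no non-zero morphisms between \'etale and multiplicative $p$-groups.
Over $K^{\sep}$, extensions of $N^+$ by $N^-$ are therefore rigid,
and they are classified by homomorphisms
\[
	q_N \colon N^+ \to H^1(K^{\sep}, N^-) = N^- \otimes K^{\sep\times}.
\]
By Galois descent, $N$ amounts to $(N^+, N^-, q_N)$ with $q_N$ equivariant.
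Let $-1$ act on $N^{\pm}$ by $\pm 1$ and let $\lambda \in \Delta$ act by
$1 + (1 \otimes \lambda) q_N$, where $q_N$ is extended by zero on $N^-$.
Since $\Delta$ is Pontryagin dual to $K^{\sep\times} \otimes \Q_p/\Z_p$,
we obtain exactly the finite $p$-primary $\G$-modules such that each $\lambda - 1$
maps the plus part into the minus part and kills the minus part.
\end{proof}

We use the same letter for a group scheme and its module.
Thus $\mu_p$ is the sign character.
If $pN = 0$, set $N^* = \Hom(N, \mu_p)$ as a $\G$-module.

Let $J$ be a non-empty finite set of places, with chosen decomposition groups $G_w$.
A \emph{pointed torsor} under $N$ is a torsor together with
a $K_w$-point of its pushout to $N^+$ for each $w \in J$.
A torsor is an extension of some $\Z/p^m\Z$ by $N$.
Hence a pointed torsor gives, and is determined by,
an affine $\G$-space $Z$ under $N$ with points $z_w$ fixed by $G_w \times \{\pm 1\}$.
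Its \emph{span} is the submodule generated by
\[
	\gamma z_w - z_{w'} \qquad (\gamma \in \G,\ w, w' \in J),
\]
taken over $O$ if $N$ is an $O$-module.
The span is the smallest submodule from which the pointed torsor comes.
In particular, it is zero only for the trivial pointed torsor.

Let $pN = 0$. A \emph{pointed extension} of $N$ is an extension
$0 \to \mu_p \to F \to N \to 0$ killed by $p$,
together with a splitting over $N^-_{K_w}$ for each $w \in J$.
Forgetting the splittings gives a class in $H^1(K, N^D)$.
The linear retractions $F \to \mu_p$ form an affine $\G$-space $Z'$ under $N^*$.
The splittings give points $z'_w \in Z'$ vanishing on $F^+$,
so the span is defined here too.

The $p$-divisible group of $A$ gives a representation of $\G$ over $\Q_p$.
Tensor it with $O$, and decompose the result using
a complete set of primitive orthogonal idempotents of $\End(A) \otimes O[1/p]$.
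We call the summands the \emph{factors} of $A$.

\begin{proposition} \label{factor}
A factor $W$ is either irreducible,
or its only non-zero proper subrepresentation is $W^-$.
\end{proposition}

\begin{proof}
Work over an open subcurve where $A$ has good ordinary reduction.
The overconvergent Dieudonn\'e isocrystal of $A$ is semisimple,
and all its endomorphisms come from $\End(A) \otimes \Q_p$
(P\'al \cite[Theorems 1.1 and 1.2]{Pal22}).
A non-zero morphism between the minimal slope parts of two irreducible
overconvergent $F$-isocrystals on a curve extends to an isomorphism
(Tsuzuki \cite[Theorem 1.3]{Tsu23}, dualized).
Hence every Galois endomorphism of the rational \'etale Tate module of $A$
comes from $\End(A) \otimes \Q_p$.
This module is semisimple (D'Addezio \cite[Theorem 1.1.2]{Dad23}).
So $W^+$ is semisimple and its endomorphism ring is a quotient of a division algebra.
Thus $W^+$ is irreducible or zero.
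The dual abelian variety gives the same for $W^-$.
Finally $W$ is indecomposable, because
$\End(A) \otimes \Z_p = \End(A[p^{\infty}])$ (de Jong \cite[Theorem 2.6]{dJ98}).
\end{proof}

\section{Selmer complexes of ordinary lattices}

Fix a non-empty finite set $S$ of places such that $\Pic(X \setminus S) = 0$
and $A$ has good ordinary reduction outside $S$.
Until Section \ref{count}, we also fix the restrictions $\chi_v$ of $\chi$
to $G_v$ for $v \in S$.
A \emph{lattice} is a $\G$-stable $O$-lattice $T$.
By taking schematic closures, its finite quotients extend to
ordinary finite flat group schemes over $X \setminus S$.
Write $T_{\chi}$ for the twist by $\zeta^{\chi}$.
Twisting changes neither the set of sublattices nor $N = T/\pi T$.

We will use representations $W$ with subspaces $L_v \subset H^1(K_v, W_{\chi})$,
$v \in S$, of two kinds.
\begin{itemize}
\item[(a)] $W$ is a factor, and $L_v$ is the corresponding summand of
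the Kummer subspace of $A_{\chi}$.
\item[(b)] $W = W_0^-$ for a reducible factor $W_0$.
Let $P_v$ be the image of the Kummer subspace of the dual of $W_{0,\chi}$
in the $H^1$ of the dual of $W_{\chi}$.
Then $L_v$ is the annihilator of a finite-dimensional subspace $P'_v \subset P_v$,
to be chosen in Proposition \ref{index}.
\end{itemize}
For $v \notin S$, let $L_v$ be the kernel of
$H^1(K_v, W_{\chi}) \to H^1(K_v, W^+_{\chi})$.
For a lattice $T \subset W$, let $L_v(T) \subset H^1(K_v, T_{\chi})$ be
the inverse image of $L_v$, and let $\overline{L}_v \subset H^1(K_v, N)$ be its image.
This is a compact subgroup.
We use local duality for finite group schemes and for abelian varieties
\cite[Chapter III, Theorems 6.10 and 7.8]{Mil06}.

\begin{proposition} \label{local} \mbox{}
\begin{enumerate}
\item \label{local1}
We have $H^0(K_v, T_{\chi}) = 0$.
The image of $\overline{L}_v$ in $H^1(K_v, N^+)$
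and that of $\overline{L}_v^{\perp}$ in $H^1(K_v, (N^-)^D)$ are finite.
\item \label{local2}
Let $v \notin S$.
The cokernel of the injection $H^1(K_v, T^-_{\chi}) \to L_v(T)$
and the group $H^2(K_v, T^-_{\chi})$ are finite $O$-modules with at most $d$ generators.
They are killed by $\pi$ if $\chi$ is ramified at $v$.
The two images in \eqref{local1} have dimension at most $d$,
and their elements vanish on the kernel of $\chi$ in the inertia group.
In case \textup{(a)}, $L_v$ is the Kummer subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
The vanishing holds because $A_{\chi}(K_v)[p^{\infty}]$ is finite.
Let $v \in S$. In case (b), $\overline{L}_v$ has finite index, which gives \eqref{local1}.
In case (a), $T_{\chi}$ is a summand of the Tate module of
an abelian variety $B$ isogenous to $A_{\chi}$.
The group $L_v(T)$ is the corresponding summand of the Kummer image,
as the latter is saturated.
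The \'etale isogeny $B/B[p]^- \to B$ has open image on $K_v$-points,
hence finite cokernel. The same holds for the dual of $B$.
This gives \eqref{local1}.

Let $v \notin S$.
Put $D_1 = W_{\chi}^+/T_{\chi}^+$ and $D_2 = \varinjlim (T^-_{\chi}/\pi^m)^D$.
The groups $H^0(K_v, D_i)$ are finite by the Weil bounds,
and they are killed by $\pi$ if $\chi$ is ramified.
The first is the torsion of $H^1(K_v, T^+_{\chi})$
and the second is dual to $H^2(K_v, T^-_{\chi})$.
The two images in \eqref{local1} lie in the images of
the boundary maps $H^0(K_v, D_i) \to H^1(K_v, D_i[\pi])$.
This proves everything except the last sentence.
Over $K_{\chi}$, Kummer classes have unramified, hence torsion, \'etale part.
So the Kummer subspace is contained in $L_v$.
The same statement for the dual gives the opposite inclusion by duality.
\end{proof}

Let $\Sigma \supset S$ and $J \ne \emptyset$ be disjoint finite sets of places.
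Assume that $\chi$ is unramified over $U = X \setminus (\Sigma \cup J)$.
Let $V$ be a finite group of characters
unramified over $U$ and trivial on $G_v$ for all $v \in \Sigma$.
Let $G$ be the quotient of $G_K$ dual to $V$,
and let $\Lambda = O[G]$ with its natural Galois action.
Define the Selmer complex $C$ as the mapping fiber of
\begin{multline*}
	R\Gamma(U, T_{\chi} \otimes \Lambda)
	\oplus \bigoplus_{v \in \Sigma} L_v(T) \otimes \Lambda[-1]
	\oplus \bigoplus_{w \in J} R\Gamma(K_w, T^-_{\chi} \otimes \Lambda) \\
	\to \bigoplus_{v \in \Sigma \cup J} R\Gamma(K_v, T_{\chi} \otimes \Lambda).
\end{multline*}
The summands of the source indexed by places are the \emph{local conditions}.

\begin{proposition} \label{matrix}
The complex $C$ is represented by $M \colon \Lambda^r \to \Lambda^s$ in degrees $1$ and $2$,
where the entries of $M$ lie in the maximal ideal.
The following hold, naturally in a finite $\Lambda$-module $R$.
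\begin{enumerate}
\item
The kernel of $M \colon R^r \to R^s$ is the group of pointed torsors under
$T_{\chi} \otimes R$ over $U$ whose class at each $v \in \Sigma$
comes from $L_v(T) \otimes R$.
\item
If $\pi R = 0$, the dual of the cokernel is the group of pointed extensions
of $N \otimes R$ over $U$ whose class at each $v \in \Sigma$
annihilates $\overline{L}_v \otimes R$.
\item
We have $r, s \ll_T \#\Sigma + \#J$ and $r - s = \sum_{v \in S} i_v$,
where $i_v$ depends only on $T_{\chi}$ over $K_v$ and on $L_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the projection formula, $C \otimes^L R$ is the same mapping fiber with coefficients in $R$.
At $v \in \Sigma$, the map from the local condition is bijective on $H^0$ and injective on $H^1$,
since $H^0(K_v, T_{\chi}) = 0$ and $L_v(T)$ is saturated.
At $w \in J$, its cone is $R\Gamma(K_w, T^+_{\chi} \otimes R)$.
So $H^0(C \otimes^L R) = 0$, and $H^1$ is the group in (1).

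Let $\pi R = 0$ and $N' = N \otimes R$.
Let $C_0(N')$ be the complex in which the local conditions at $\Sigma$ are replaced by zero.
For a pointed extension $F$, define $C_0(F)$ with the same local conditions,
mapped to $F$ by the splittings.
The triangle $R\Gamma_c(U, \mu_p) \to C_0(F) \to C_0(N')$ gives a functional
\begin{equation} \label{functional}
	H^2(C_0(N')) \to H^3_c(U, \mu_p) = \F_p.
\end{equation}
In this way the exact sequence
\begin{multline*}
	\bigoplus_J H^1(K_w, N'^-) \to H^2_c(U, N') \to H^2(C_0(N')) \\
	\to \bigoplus_J H^2(K_w, N'^-) \to H^3_c(U, N') \to H^3(C_0(N')) \to 0
\end{multline*}
is paired, in reverse order, with the exact sequence
\begin{multline*}
	0 \to H^0(U, N'^D) \to \bigoplus_J H^0(K_w, (N'^-)^D)
	\to \{\text{pointed extensions}\} \\
	\to H^1(U, N'^D) \to \bigoplus_J H^1(K_w, (N'^-)^D).
\end{multline*}
The groups $H^i_c(U, N')$ and $H^{3-i}(U, N'^D)$ are Pontryagin dual
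\cite[Theorem 1.1]{DH19}.
By local duality and the five lemma, $H^3(C_0(N')) = 0$
and $H^2(C_0(N'))$ is dual to the group of pointed extensions.
Now $H^2(C \otimes^L R)$ is the quotient of $H^2(C_0(N'))$
by the images of the groups $\overline{L}_v \otimes R$.
So its dual is the group in (2), and the higher cohomology vanishes.

Let $C_1$ be the complex for $N$ with local condition $R\Gamma(K_v, N^-)$
at every $v \in \Sigma \cup J$.
It is an extension of $R\Gamma_c(U, N^+)$ by $R\Gamma(U, N^-)$,
and the latter is dual to $R\Gamma_c(U, (N^-)^D)$.
For a fixed finite \'etale group over $X \setminus S$,
the complex $R\Gamma_c(U, \cdot\,)$ has cohomology of dimension $\ll \#\Sigma + \#J$.
Its Euler characteristic is zero, since the geometric cohomology is finite.
So the same is true of $C_1$.
We compare the local conditions of $C_1$ and $C \otimes^L \F_p$.
At $v \in S$, by Proposition \ref{local} \eqref{local1},
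both receive a map with finite cone from a finite index subgroup of $H^1(K_v, N^-)$
placed in degree $1$.
This changes the Euler characteristic by a local integer $-i_v$.
At $v \in \Sigma \setminus S$, both receive a map from
$H^1(K_v, T^-_{\chi}) \otimes^L \F_p[-1]$.
By Proposition \ref{local} \eqref{local2}, the cones are derived reductions of
finite $O$-modules with at most $d$ generators.
So they have bounded cohomology and Euler characteristic zero.

Thus $C \otimes^L \F_p$ has finite cohomology, concentrated in degrees $1$ and $2$,
with dimensions $r$ and $s$ as in (3).
As $C$ is bounded and derived $\pi$-complete, Nakayama's lemma gives $M$.
\end{proof}

The matrix has at least as many rows as columns:

\begin{proposition} \label{index}
In case \textup{(a)} we have $r \le s$.
In case \textup{(b)} the spaces $P'_v$ can be chosen, depending only on $(\chi_v)_{v \in S}$,
so that $r \le s$.
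\end{proposition}

\begin{proof}
The integer $i = r - s$ depends only on the data at $S$.
It does not depend on the lattice, as one sees after inverting $p$.
In case (b), enlarging $P'_v$ by one dimension lowers $i$ by one.
So we are done if some $P_v$ is infinite-dimensional.
Otherwise take $P'_v = P_v$. Then $L_v$ maps into the Kummer subspace, as in case (a).

Fix one $\chi$. There are finite separable extensions $K_j/K$ of degrees $d_j \to \infty$,
completely split at $S$ and unramified over $K_1$.
Indeed, take for $K_1$ a quadratic extension split at $S$ and ramified at many places.
Its $2$-class field tower split above $S$ is infinite
by the Golod--Shafarevich inequality \cite[Section 2.7]{NX01}.
Apply Proposition \ref{matrix} over $K_j$ with $V = 0$.
The $H^1$ of the resulting complex has rank at least $d_j i$.
After inverting $p$, it injects into the compact Selmer group of $A_{\chi}$ over $K_j$,
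because the \'etale Tate modules have no invariants at good ordinary places.
So the analytic rank $\rho_j$ of $A_{\chi}$ over $K_j$ is at least $d_j i$.

It remains to show that $\rho_j = o(d_j)$.
The genus of $K_j$ and the degree of the $L$-function are $\ll d_j$
by the Grothendieck--Ogg--Shafarevich formula.
Let $N_m$ be the number of $\F_{q^m}$-points of the curve of $K_j$.
For an integer $Y \ge 1$, put $\sigma = \sum_{0 < m < Y} (1 - m/Y) N_m q^{-m/2}$.
The Fej\'er kernel $\sum_{|m| < Y} (1 - |m|/Y) z^m$ is non-negative on $|z| = 1$
and has value $Y$ at $z = 1$.
Summing it over the normalized zeros of the zeta function gives $\sigma \ll d_j + O_Y(1)$.
Summing it over those of the $L$-function gives $Y \rho_j \ll d_j + \sigma + O_Y(1)$.
Let $j \to \infty$ and then $Y \to \infty$.
\end{proof}

We fix such spaces $P'_v$ from now on.

\section{Leading forms of Selmer matrices} \label{leading}

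Let $n$ be large. Set $t = 2p^d + 1$ and $\delta = \exp(-n^{1/3})$.
Fix $1/2 = a_0 < \dots < a_t = 2/3$ and let $I_i = (n^{a_{i-1}}, n^{a_i}]$.
A \emph{configuration} consists of
\begin{itemize}
\item a set $\Sigma \supset S$ with $\#(\Sigma \setminus S) \le (\log n)^2$,
\item ramified characters $\chi_v$ of $G_v$ for $v \in \Sigma \setminus S$,
whose conductors have total degree at most $n$, and
\item a set $J = \{w_1, \dots, w_t\}$ disjoint from $\Sigma$, with $\deg w_i \in I_i$.
\end{itemize}
Let $V_w$ be the group of characters of conductor at most $2w$ that are trivial at $\Sigma$,
and let $V = \bigoplus_{w \in J} V_w$.
By class field theory, $V_w$ is the group of characters of
$(\Order_w/\mathfrak{m}_w^2)^{\times}$ that kill $\Order(X \setminus \Sigma)^{\times}$.
So $\dim V_w \ge \deg w - \#\Sigma$,
and an element of $V_w$ is determined by its restriction to the inertia group at $w$.
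Let $\chi$ be unramified over $U$ with the given restrictions at $\Sigma$.
In this section we fix a lattice $T$ and an integer $k \ge 3$,
and implied constants may depend on them.
We have $r, s \ll (\log n)^2$.

For $\psi_1, \dots, \psi_k \in V$, consider the ring homomorphism
\begin{equation} \label{toR}
	\Lambda \to R_k = \F_p[\eps_1, \dots, \eps_k]/(\eps_1^2, \dots, \eps_k^2),
	\qquad g \mapsto \prod_i (1 + \psi_i(g) \eps_i).
\end{equation}
Let $D_k f(\psi_1, \dots, \psi_k)$ be the coefficient of $\eps_1 \cdots \eps_k$
in the image of $f \in \Lambda$. It is a multilinear form.
Write $H = \F_p^r$ and $H' = \F_p^s$.
By Proposition \ref{matrix}, these are groups of
pointed torsors and pointed extensions for $N$.
For $x \in H$ and $y \in H'$, we are going to study the form
\[
	\Phi_{x \otimes y} = {}^t y \cdot D_k M \cdot x \colon V^k \to \F_p.
\]

Fix $\psi_1, \dots, \psi_{k-1}$ such that $M$ maps to zero in $R = R_{k-1}$.
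Put $N' = N \otimes R$.
Then $x \otimes 1 \in R^r$ is a pointed torsor $\tilde{x}$ under $N'$.
Pairing $R^s$ with $y$ and taking the top coefficient
defines a pointed extension $\tilde{y}$ of $N'$, with underlying group $F$.
The class $\tilde{x} \cup \tilde{y} \in H^2(U, \mu_p) = \Br(U)[p]$ is locally trivial,
hence zero. So $\tilde{x}$ lifts to some $b \in H^1(U, F)$,
which is unique up to $\Order(U)^{\times}$.
View $b$ as an extension $E$ of $\F_p$ by $F$.
Let $\tilde{Z}$ be the product of the affine spaces of $\tilde{x}$ and $\tilde{y}$,
with marked points $\tilde{u}_w$.
For $(z, z') \in \tilde{Z}$ fixed by $-1$, set
\[
	h(z, z') = (z' \otimes 1)\, q_E(z) \in K^{\sep\times}/p.
\]
This function is $G_K$-equivariant.
Changing $b$ by $u \in \Order(U)^{\times}$ multiplies it by $u$.
Let $K'$ be the splitting field of $E^+ \oplus E^-$.
Then $h(z, z')$ belongs to $H^1(U_{K'}, \mu_p) \subset K'^{\times}/p$,
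where $U_{K'}$ is the normalization of $U$ in $K'$.
Indeed, it is the class of $E$ pulled back by $z$ and pushed out by $z'$.
In the same way, $h(\tilde{u}_w)$ defines a class $h_w \in K_w^{\times}/p$.

\begin{proposition} \label{height}
For $\psi \in V$, we have
$\Phi_{x \otimes y}(\psi_1, \dots, \psi_{k-1}, \psi) = \pm \sum_{w \in J} \psi(h_w)$,
where $\psi$ is evaluated by local reciprocity.
\end{proposition}

\begin{proof}
Let $G_K$ act on $\F_p[\eps_k]$ by $1 + \psi \eps_k$, and let $\beta$ be the Bockstein map
obtained by tensoring with $0 \to \F_p \to \F_p[\eps_k] \to \F_p \to 0$.
By the matrix description of $C$, the left-hand side is $\tilde{y}(\beta \tilde{x})$.

Define $C'(F)$ and $C'(N')$ like $C_0(F)$ and $C_0(N')$,
but with the local condition $\F_p[-1]$ at each $v \in \Sigma$,
mapped by a cocycle representing $b$.
We have a triangle
\[
	R\Gamma_c(U, \mu_p) \to C'(F) \to C'(N'),
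\]
with boundary map $\partial$, and a morphism $C'(N') \to C \otimes^L R$.
Both can be tensored with the above sequence, since $\psi$ is trivial at $\Sigma$.
The class $\tilde{x}$ has a tautological lift $x' \in H^1(C'(N'))$.
By \eqref{functional},
\[
	\tilde{y}(\beta \tilde{x}) = \partial \beta x' = -\beta \partial x'.
\]
We compute $\partial x'$ using the lift $b$.
There is no discrepancy at $\Sigma$.
At $w \in J$, the marked point reduces $b$ to a torsor under $F^- = \mu_p \times N'^-$,
and the discrepancy is its first component $h_w$.
So $\partial x'$ is, up to sign, the image of $(h_w)_w$ in $H^2_c(U, \mu_p)$.
The map $\beta$ sends this image to the sum of the local invariants of
$\psi \cup h_w$, again up to sign.
\end{proof}

Let $\Pi(x, y) \subset N \oplus N^*$ be the span of the product of
the pointed affine spaces of $x$ and $y$. Consider the condition
\begin{equation} \label{sym}
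	\langle a_1, a_2^* \rangle = (-1)^{k-1} \langle a_2, a_1^* \rangle
	\quad \text{for all } (a_1, a_1^*), (a_2, a_2^*) \in \Pi(x, y).
\end{equation}

\begin{proposition} \label{comm}
Let $J_0 \subset J$ be a non-empty subset whose marked points already give the span $\Pi(x, y)$.
Assume that the $V_w$-components of $\psi_1, \dots, \psi_{k-1}$ are linearly independent
for each $w \in J_0$.
If some value of $h$ comes from $\Order(U)^{\times}$, then \eqref{sym} holds.
\end{proposition}

\begin{proof}
After changing $b$, we may assume that $h(z, z')$ is trivial for some $(z, z')$.
Let $\nu \colon E \to \F_p \to \mu_p \to E$ be a non-zero linear map.
Suppose that an element $\lambda \gamma$ of $\G$,
with $\lambda \in \Delta$ and $\gamma \in G_K \times \{\pm 1\}$,
acts on $E$ by $1 + c\nu$.
It acts trivially on $E^-$ and $E/E^-$, so $\gamma$ acts trivially.
Hence $c$ is a multiple of $\lambda(h(z, z'))$, and $c = 0$.

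Let $\G_0$ be the kernel of the action on $N' \oplus \mu_p$.
It acts on $\tilde{Z}$ through a group of translations $\Theta \subset N' \oplus N'^*$.
Put
\[
	\omega((a_1, a_1^*), (a_2, a_2^*))
	= \langle a_1, a_2^* \rangle - \langle a_2, a_1^* \rangle.
\]
The commutator of two elements of $\G_0$ with translations $m_1, m_2$
acts on $E$ by $1 + \omega(m_1, m_2) \nu$, for a suitable normalization of $\nu$.
So $\omega$ vanishes on $\Theta$.

For $w \in J_0$, choose $g_{i,w}$ in the inertia group at $w$
with $\psi_i(g_{i,w}) = 1$ and $\psi_j(g_{i,w}) = 0$ for $j \ne i$.
It fixes $\tilde{u}_w$.
Its linear part $g_i$ is $1 + \eps_i$ on $N'$ and $1 - \eps_i$ on $N'^* = N^* \otimes R$,
and commutes with $\G$.
For $\gamma \in \G$, the element $\gamma g_{i,w} \gamma^{-1} g_{i,w'}^{-1}$ thus lies in $\G_0$
and translates by $(1 - g_i)(\gamma \tilde{u}_w - \tilde{u}_{w'})$.
Hence $(g_i - 1) \tilde{\Pi} \subset \Theta$,
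where $\tilde{\Pi}$ is the span of $\tilde{Z}$ formed with $J_0$.
Since $k \ge 3$ and the $g_i$ preserve $\omega$, we get for $m_1, m_2 \in \tilde{\Pi}$
\[
	\omega \Bigl( \prod_{i=1}^{k-1} (g_i - 1) m_1, m_2 \Bigr)
	= \omega \Bigl( \prod_{i=1}^{k-2} (g_i - 1) m_1, (g_{k-1}^{-1} - 1) m_2 \Bigr) = 0.
\]
The product on the left acts by $\eps_1 \cdots \eps_{k-1}$ on $N'$
and by $(-1)^{k-1} \eps_1 \cdots \eps_{k-1}$ on $N'^*$.
So this is \eqref{sym} for the images of $m_1, m_2$ in $N \oplus N^*$.
Finally, $\tilde{\Pi}$ surjects onto $\Pi(x, y)$.
\end{proof}

We next show that a non-trivial value of $h$ is usually visible modulo $\mathfrak{m}_w^2$.
Since $h$ depends on $w$, we test it at two places at once.
Write $J = J_0 \sqcup \{Q, Q'\}$, $\Omega = \Sigma \cup J_0$ and
$V_0 = \bigoplus_{w \in J_0} V_w$.
Let $\psi_1, \dots, \psi_{k-1} \in V_0$ be arbitrary.
Consider the pairs of classes in
$H^1(X \setminus \Omega, N'^+)$ and $H^1(X \setminus \Omega, (N'^-)^D)$
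that are trivial at $J_0$ and come from
$\overline{L}_v \otimes R$ and $\overline{L}_v^{\perp} \otimes R$ at each $v \in \Sigma$.
Let $\mathcal{K}$ be the set of splitting fields of the corresponding pairs of extensions.
It contains every field $K'$ that can occur above.
It depends on the local data at $\Sigma$, on $J_0$ and on the $\psi_i$,
but not on $Q$ and $Q'$.

Call $(Q, Q')$ \emph{exceptional} for $(\psi_1, \dots, \psi_{k-1})$ if there are
$K' \in \mathcal{K}$, a class $h \in H^1(U_{K'}, \mu_p)$ not coming from $\Order(U)^{\times}$,
and $u, u' \in \Order(U)^{\times}$,
such that $\dlog(h/u)$ has a zero above $Q$ and $\dlog(h/u')$ has a zero above $Q'$.

\begin{proposition} \label{rare}
Fix all the data except $Q$ and $Q'$, and fix the degrees of $Q$ and $Q'$.
For large $n$, the proportion of exceptional pairs is at most $\delta^3$.
\end{proposition}

\begin{proof}
By Proposition \ref{local} and d\'evissage to $N^+$ and $(N^-)^D$,
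the classes defining $\mathcal{K}$ form spaces of dimension $\ll \#\Omega$.
Each $K' \in \mathcal{K}$ has bounded degree, and its genus is $\ll n$.
Indeed, its completions above $S$ range over a fixed finite set.
Its ramification at $v \in \Sigma \setminus S$ is killed by the extension defined by $\chi_v$,
and that at $J_0$ by the extension defined by the $\psi_i$.

Let $\Omega'$ be obtained from $\Omega$ by adding at most two places of degree at most $n$.
Call a place outside $\Omega'$ \emph{critical} for $\Omega'$ if
$\dlog f$ has a zero above it for some $K' \in \mathcal{K}$ and some non-trivial
$f \in H^1((X \setminus \Omega')_{K'}, \mu_p)$.
The field $K'$ is a $p$-extension of the splitting field of $N^+ \oplus N^-$.
So the composition factors of $\Res_{K'/K} \F_p$ belong to
a fixed finite set of modules unramified outside $S$,
and the last $H^1$ has dimension $\ll \#\Omega$.
A non-trivial $f$ is not a $p$-th power.
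Hence $\dlog f$ is a non-zero differential with at most simple poles, all above $\Omega'$,
and it has $\ll n$ zeros.
Thus the number of critical places is at most some $b_n = \exp(O((\log n)^2))$.

Let $(Q, Q')$ be exceptional.
If $\dlog(h/u)$ has no pole above $Q$, then $Q$ is critical for $\Omega \cup \{Q'\}$.
Such pairs have proportion at most $b_n/\pi_Q$,
where $\pi_Q$ is the number of places of degree $\deg Q$.

Otherwise the valuations of $h$ above $Q$ are not all equal modulo $p$.
Then $\dlog h'$ has a pole above $Q$, where $h' = h/u'$.
Record the field $K'$, a zero of $\dlog h'$ above $Q'$,
and the valuations of $h'$ above $Q'$ modulo $p$.
After enlarging $b_n$, there are at most $b_n$ records for each $Q'$.
Suppose that $(Q_1, Q')$ and $(Q_2, Q')$ have the same record and $Q_1 \ne Q_2$.
The quotient of the two classes $h'$ is non-trivial, by its valuations above $Q_1$.
It shows that $Q'$ is critical for $\Omega \cup \{Q_1, Q_2\}$.
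By Cauchy--Schwarz, the proportion $\alpha$ of pairs of this second kind satisfies
\[
	\alpha^2/b_n \le 1/\pi_Q + b_n/\pi_{Q'}.
\]
Both degrees exceed $n^{1/2}$, so the result follows.
\end{proof}

Call the configuration \emph{regular} for $(T, k)$ if every pair of distinct places $Q, Q' \in J$
is exceptional for a proportion at most $\delta$ of the tuples in $V_0^{k-1}$.

A \emph{multilinear set} in $V^{k-1}$ is the common zero set of multilinear forms,
each in some of the variables.
Any two multilinear sets are positively correlated (compare \cite{Lov19}).
To see this, note that their indicator functions have non-negative Fourier coefficients
in each variable separately, and that averaging over one variable preserves this property.
For such functions of one variable, Parseval's identity gives $\E(fg) \ge \E f \cdot \E g$.
Now average over the variables one at a time.
In particular, a multilinear set defined by $m$ forms has density at least $p^{-m}$.

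The \emph{bias} of a multilinear form $\Phi$ on $V^k$ is the average of
$e^{2\pi\sqrt{-1}\,\Phi/p}$ (with the usual meaning of $\pi$ in this one formula).
It is the density of the multilinear set of tuples with
$\Phi(\psi_1, \dots, \psi_{k-1}, \cdot\,) = 0$.
Hence $\bias(\Phi + \Phi') \ge \bias(\Phi) \bias(\Phi')$.

\begin{proposition} \label{biased}
Assume that $n$ is large and the configuration is regular for $(T, k)$.
If $\bias(\Phi_{x \otimes y}) > \delta^{1/2}$, then \eqref{sym} holds.
\end{proposition}

\begin{proof}
Let $u_w$ be the marked points of the product of the affine spaces of $x$ and $y$.
At most $p^d$ points of this product are fixed by $-1$.
As $t = 2p^d + 1$, three of the $u_w$ lie in one $G_K$-orbit.
Let $Q$ and $Q'$ be two of the three places, and write $\sigma u_Q = u_{Q'}$.
The marked points in $J_0 = J \setminus \{Q, Q'\}$ then give the span $\Pi(x, y)$.

Let $\overline{\Lambda}$ be the quotient of $\F_p[G]$ by the entries of $M$.
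Apply Proposition \ref{matrix} to $\overline{\Lambda}$ and to its linear dual.
Then $x \otimes 1$ and $y \otimes 1$ define a pointed affine space under
$(N \oplus N^*) \otimes \overline{\Lambda}$,
of which every $\tilde{Z}$ above is a pushout.
In this space, the difference $\sigma \tilde{u}_Q - \tilde{u}_{Q'}$
has at most $d$ coordinates, all in the maximal ideal.
Lift them to $\F_p[G]$.
Let $Y_1$ be the set of tuples in $V_0^{k-1}$ for which
these lifts and the entries of $M$ all map to zero in $R$.
It is a multilinear set, of density at least $p^{-2^k(rs+d)}$ in $V_0^{k-1}$.
Let $Y_2 \subset V^{k-1}$ be the set of tuples with
$\Phi_{x \otimes y}(\psi_1, \dots, \psi_{k-1}, \cdot\,) = 0$.

Suppose that \eqref{sym} fails.
Take a tuple in $Y_1 \cap Y_2$ that satisfies
the independence condition of Proposition \ref{comm}.
Then $h = h(\tilde{u}_Q)$ does not come from $\Order(U)^{\times}$.
Since $\Pic(U) = 0$, the elements of $V_Q$ trivial at $J \setminus \{Q\}$ are
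exactly the characters of $K_Q^{\times}/(1 + \mathfrak{m}_Q^2) \Order(U)^{\times}$.
By Proposition \ref{height}, they all kill $h_Q$.
So $\dlog(h/u)$ has a zero above $Q$ for some $u \in \Order(U)^{\times}$.
The same applies to $Q'$ and $h(\tilde{u}_{Q'}) = \sigma h$.
Thus $(Q, Q')$ is exceptional for this tuple.
By positive correlation and regularity,
\[
	\bias(\Phi_{x \otimes y})
	\le \frac{\#(Y_1 \cap Y_2)}{\# Y_1}
	\le p^{2^k(rs+d)} \Bigl( \delta + \sum_{w \in J_0} p^{k - \dim V_w} \Bigr)
	\le \delta^{1/2}. \qedhere
\]
\end{proof}

Define $\Phi_{\tau}$ for $\tau \in H \otimes H'$ by linearity.
Let $B_k \subset H \otimes H'$ be the subspace generated by the $\tau$ with
$\bias(\Phi_{\tau})^{rs} > \delta^{1/2}$.
Say that $x \in H$ is \emph{generating} if its span is $N$.

\begin{proposition} \label{tensor}
Let $n$ be large and let $x \in H$ be generating.
\begin{enumerate}
\item \label{tensor1}
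If the configuration is regular for $(T, k)$,
then at most $p^{d^2}$ elements $y \in H'$ satisfy $x \otimes y \in B_k$.
\item \label{tensor2}
If it is also regular for $(T, k+1)$ and $x \otimes y \in B_k \cap B_{k+1}$, then $y = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
An element of $B_k$ is a sum of at most $rs$ generators,
so its bias exceeds $\delta^{1/2}$.
Thus $x \otimes y \in B_k$ implies \eqref{sym}.
The module $\Pi(x, y)$ surjects onto $N$, and by \eqref{sym} it meets $0 \oplus N^*$ trivially.
So it is the graph of a homomorphism $N \to N^*$, and $y$ is the pushout of $x$ along it.
This proves \eqref{tensor1}.
If \eqref{sym} holds with both signs, the homomorphism is zero since $p$ is odd.
This proves \eqref{tensor2}.
\end{proof}

\section{Selmer groups in linear families of twists}

Keep the notation of Section \ref{leading}, and let $\psi \in V$ be uniformly random.
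The substitution $g \mapsto \zeta^{\psi(g)}$ gives a matrix $M(\psi)$ over $O$.
Its kernel modulo $\pi^j$ is a group of pointed torsors under $T_{\chi+\psi}/\pi^j$,
which we denote by $\Sel_j(T)$.
Let $H_j \subset H$ and $H'_j \subset H'$ be the reductions modulo $\pi$ of
the kernels of $M(\psi)$ and ${}^t M(\psi)$ modulo $\pi^j$.
Put $r_j(T) = \dim H_j$.
By the Smith normal form, $\dim H'_j = r_j(T) + s - r \ge r_j(T)$,
and $H_{j+1}$ is the kernel of the pairing
\begin{equation} \label{pairing}
	H_j \times H'_j \to \F_p, \qquad
	(x, y) \mapsto \pi^{-j} \cdot {}^t \hat{y}\, M(\psi)\, \hat{x} \bmod \pi.
\end{equation}
Here $\hat{x}$ and $\hat{y}$ are lifts lying in the kernels modulo $\pi^j$.
We identify $s \times r$ matrices over $\F_p$ with linear forms on $H \otimes H'$.

\begin{proposition} \label{fourier}
Let $M'$ be any matrix over $\Lambda$ with $\ll (\log n)^2$ rows and columns.
Let $\theta$ be uniformly random in $B_k^{\perp}$ and independent of $\psi$.
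For large $n$, adding $\pi^k \theta$ to the first entry of
\[
	\bigl( M(\psi) \bmod \pi^{k+1},\ M'(\psi) \bmod \pi^k \bigr)
\]
changes its distribution by at most $\exp(-n^{1/4})$ in total variation.
\end{proposition}

\begin{proof}
For $f = \sum f_g g \in \Lambda$, the $k$-fold difference of $f(\psi)$
in the directions $\psi_1, \dots, \psi_k$ is
\[
	\sum_g f_g \zeta^{\psi(g)} \prod_i (\zeta^{\psi_i(g)} - 1)
	\equiv \pi^k D_k f(\psi_1, \dots, \psi_k) \pmod{\pi^{k+1}}.
\]
Take a complex character of the additive group in which the pair lies.
Its restriction to $\pi^k$ times the first factor corresponds to some $\tau \in H \otimes H'$.
If $\tau \in B_k$, the Fourier coefficient is not affected by $\theta$.
Otherwise $\theta$ makes it zero.
In that case, $k$ applications of Cauchy--Schwarz bound the original coefficient by
$\bias(\Phi_{\tau})^{1/2^k} \le \delta^{1/(2^{k+1} rs)}$.
There are only $\exp(O((\log n)^4))$ characters.
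\end{proof}

Adding $\pi^k \theta$ preserves $H_k$ and $H'_k$,
and adds the restriction of $\theta$ to the pairing \eqref{pairing}.
Proposition \ref{tensor} concerns only generating classes,
so we now vary the lattice.

\begin{proposition} \label{kill}
Let $T_0$ be a lattice and $c \ge 0$ an integer.
Let $\mathcal{T}$ be the set of lattices between $\pi^c T_0$ and $T_0$.
Fix $k_0 \ge c + 3$ and $\kappa > k_0 + 3c + 1$.
Assume that
\begin{itemize}
\item the configuration is regular for all $(T, k)$ with
$T \in \mathcal{T}$ and $3 \le k \le \kappa$,
\item $\mathcal{E} \subset V$ is an event that depends only on $M'(\psi) \bmod \pi^{k_0}$,
with $M'$ as in Proposition \ref{fourier}, and
\item for $\psi \in \mathcal{E}$ and $j \ge k_0$,
every element of $\Sel_j(T_0)$ that is non-zero modulo $\pi$
has span containing $\pi^c T_0/\pi^j T_0$.
\end{itemize}
Then, with a constant $C_2$ depending only on $d$ and $\#\mathcal{T}$,
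\[
	\Pr(\mathcal{E} \text{ and } r_{\kappa}(T_0) \ge 1)
	\le \frac{C_2}{\kappa - k_0 - 3c - 1} + o(1)
	\qquad (n \to \infty).
\]
\end{proposition}

\begin{proof}
Let $\gamma_k(T)$ be the number of generating elements of $H_k$ for the lattice $T$.
We first claim that, on $\mathcal{E}$ and for $k \ge k_0$,
\begin{equation} \label{gen}
	p^{r_{k+c}(T_0)} - 1 \le \sum_{T \in \mathcal{T}} \gamma_k(T).
\end{equation}
Lift a non-zero $x \in H_{k+c}$ to $\xi \in \Sel_{k+c}(T_0)$.
Its span is $T/\pi^{k+c} T_0$ for some $T \in \mathcal{T}$.
So $\xi$ comes from a pointed torsor under this group.
Push it out to a pointed torsor $\xi'$ under $T/\pi^k T$.
At $v \in \Sigma$, the class $\xi$ is the image of an element of $L_v(T_0)$
that dies in $H^1(K_v, (T_0/T)_{\chi})$ and so comes from $L_v(T)$.
Its image differs from $\xi'$ by a boundary from $H^0(K_v, (T_0/T)_{\chi})$,
and such boundaries come from the torsion of $L_v(T)$.
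Hence $\xi' \in \Sel_k(T)$.
Its reduction modulo $\pi$ is generating and maps to $x$ under $T/\pi T \to T_0/\pi T_0$.
This proves \eqref{gen}.

Next we bound the ranks at one level.
Let $x \in H_k$ be generating.
By Proposition \ref{tensor} \eqref{tensor1}, the functionals $\theta(x, \cdot\,)$
with $\theta \in B_k^{\perp}$ form a subspace of codimension at most $d^2$
in the dual of $H'_k$.
So after adding $\pi^k \theta$, the element $x$ lies in $H_{k+1}$
with probability at most $p^{d^2 - r_k(T)}$.
By Proposition \ref{fourier}, $\E\, \gamma_{k+1}(T) \le p^{d^2} + o(1)$.
The natural map $\varinjlim \Sel_j(T) \to \varinjlim \Sel_j(T_0)$
has kernel killed by $\pi^c$, so $r_{j+c}(T) \le r_j(T_0)$.
Set $k_1 = k_0 + 2c + 1$. Together with \eqref{gen}, these bounds give
\begin{equation} \label{tight}
	\sum_{T \in \mathcal{T}} \E \bigl( 1_{\mathcal{E}}\, r_{k_1}(T) \bigr) \le C_3 + o(1),
\end{equation}
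where $C_3$ depends only on $d$ and $\#\mathcal{T}$.

For $j \ge k_1$, let $\mathcal{E}_j(T)$ be the event that $\mathcal{E}$ holds
and $H_j \otimes H'_j \not\subset B_j$.
It depends only on $M(\psi)$ and $M'(\psi)$ modulo $\pi^j$.
On this event, after adding $\pi^j \theta$,
the pairing \eqref{pairing} is non-zero with probability at least $1/2$.
So Proposition \ref{fourier} gives
\[
	\Pr(\mathcal{E}_j(T))
	\le 2\, \E \bigl( 1_{\mathcal{E}} (r_j(T) - r_{j+1}(T)) \bigr) + o(1).
\]
By \eqref{tight}, the sum of these probabilities over
$T \in \mathcal{T}$ and $k_1 \le j \le \kappa$ is at most $2 C_3 + o(1)$.

Suppose that $\mathcal{E}$ holds and $r_{\kappa}(T_0) \ge 1$. Let $k_1 \le k < \kappa - c$.
By \eqref{gen}, for some $T$ there is a generating $x \in H_{k+1}$.
There is also a non-zero $y \in H'_{k+1}$, since $s \ge r$.
By Proposition \ref{tensor} \eqref{tensor2},
either $\mathcal{E}_k(T)$ or $\mathcal{E}_{k+1}(T)$ holds.
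Summing over $k$ gives the result with $C_2 = 4 C_3$.
\end{proof}

\begin{proposition} \label{coset}
For every $\eta > 0$, there is a finite list of pairs $(T, k)$ with the following property.
If $n$ is large and the configuration is regular for all of them,
then $\Sel_{p^{\infty}}(A_{\chi+\psi}/K)$ is infinite
for a proportion at most $\eta$ of the $\psi \in V$.
\end{proposition}

\begin{proof}
Choose a lattice $T_0$ in each factor $W$.
By Proposition \ref{local}, the rational compact Selmer group of $A_{\chi+\psi}$ is
the direct sum of the rational kernels of the matrices $M(\psi)$ of these lattices.
So it is enough to make $\Pr(r_{\kappa}(T_0) \ge 1)$ arbitrarily small for one factor.

We use the following remark.
If every vector of a compact subset of $T_0$ generates $W$,
then there is a $c$ such that each of them generates a lattice containing $\pi^c T_0$.
This holds because the latter condition is open for each $c$, by Nakayama's lemma.

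Suppose that $W$ is irreducible.
Apply the remark to $T_0 \setminus \pi T_0$,
and then Proposition \ref{kill} with $\mathcal{E} = V$ and $\kappa$ large.

Suppose that $W$ is reducible.
By Proposition \ref{factor}, $W^-$ is irreducible.
The previous argument applies to $T_0^-$ with the local conditions (b).
So for a suitable $m$, the event $\mathcal{E} = \{r_m(T_0^-) = 0\}$
has probability as close to $1$ as we wish.
It depends only on the matrix of $T_0^-$ modulo $\pi^m$.

We claim that there is a constant $c_0$ as follows:
if an element of $\Sel_j(T_0)$ comes from a torsor $\xi$ under $T^-_{0,\chi+\psi}/\pi^j$,
then $\pi^{c_0} \xi \in \Sel_j(T_0^-)$.
At $v \in \Sigma$, the obstruction to lifting $\xi$ to $H^1(K_v, T^-_{0,\chi})$
lies in the torsion of $H^2(K_v, T^-_{0,\chi})$.
At $v \notin S$, this is killed by $\pi$ and there is no further condition.
At $v \in S$, it is a fixed finite group.
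Moreover $\xi$ annihilates the reduction of a fixed lattice in $P'_v$,
and this lattice pairs non-degenerately with the free module
$H^1(K_v, T^-_{0,\chi})/L_v(T_0^-)$ of finite rank.
This proves the claim.

Let $\psi \in \mathcal{E}$ and $j \ge m' = m + c_0$.
Take an element of $\Sel_j(T_0)$ that is non-zero modulo $\pi$.
If its span were contained in $\pi^{m'} T_0 + T_0^-$,
the claim would give an element of $\Sel_{m'}(T_0^-)$ with annihilator $\pi^m O$.
This contradicts $r_m(T_0^-) = 0$.
So the span contains the image of a vector of
$T_0 \setminus (\pi^{m'} T_0 + T_0^-)$.
Every vector of this compact set generates $W$, by Proposition \ref{factor}.
The remark and Proposition \ref{kill} now finish the proof.
\end{proof}

\section{Passage to the ordering by conductor} \label{count}

Let $\mathcal{I}_n$ be the set of families of characters of the groups $\Order_v^{\times}$,
almost all trivial, whose conductors have total degree at most $n$.
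By class field theory, the map $\mathcal{F}_n \to \mathcal{I}_n$ has bounded fibers.
Its image is the intersection of $\mathcal{I}_n$ with a fixed subgroup of finite index.
Statement \eqref{count1} below is due to Lagemann \cite{Lag12};
we include the calculation since the other statements use it.

\begin{proposition} \label{counting} \mbox{}
\begin{enumerate}
\item \label{count1}
We have $\#\mathcal{F}_n \asymp \#\mathcal{I}_n \asymp q^n n^{p-2}$.
\item \label{count2}
For every $\eta > 0$, the tuple $(\chi_v)_{v \in S}$ lies in a fixed finite set
for all but a proportion $\eta$ of $\mathcal{F}_n$.
\item \label{count3}
Almost all $\chi$ are ramified at no more than $(\log n)^2$ places,
and for each $i$ have conductor exponent $2$ at some place with degree in $I_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $|v| = q^{\deg v}$.
The conductor exponents of ramified characters are the $e + 1$ with $e \ge 1$ prime to $p$.
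The exponent $e + 1$ occurs for $(|v| - 1) |v|^{e - 1 - \lfloor e/p \rfloor}$
characters of $\Order_v^{\times}$.
Weight a family of conductor degree $m$ by $(z/q)^m$.
On a disc of radius slightly larger than $1$, the Euler factor at $v$ is
\[
	1 + |v|^{-1} \sum_{j=2}^{p} z^{j \deg v} + O(|v|^{-3/2}).
\]
Compare it with the Euler factors of the zeta function of $X$.
The generating series is then $\prod_{j=2}^{p} (1 - z^j)^{-1}$ times a function that is
holomorphic near the closed unit disc and non-zero at $1$.
The pole at $1$ has order $p - 1$ and the other poles have lower order.
So $\#\mathcal{I}_n \sim c\, q^n n^{p-2}$ for some $c > 0$.
Translating by fixed coset representatives raises the conductor degree by a bounded amount.
Hence any subgroup of finite index has positive lower density, and \eqref{count1} follows.

It is now enough to prove \eqref{count2} and \eqref{count3} in $\mathcal{I}_n$.
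Since $\#\mathcal{I}_{n-j} \ll q^{-j} \#\mathcal{I}_n$,
the proportion of families with exponent $e + 1$ at $v$ is
$\ll |v|^{-1 - \lfloor e/p \rfloor}$.
This gives \eqref{count2}, and shows that the mean number of ramified places is $\ll \log n$.
Let $v \ne v'$ have degree in $I_i$.
By this bound and the asymptotic formula,
exponent $2$ occurs at $v$ with probability $(1 + o(1))/|v|$,
and at both $v$ and $v'$ with probability $(1 + o(1))/(|v| |v'|)$.
The sum of $1/|v|$ over these places tends to infinity.
So Chebyshev's inequality gives \eqref{count3}.
\end{proof}

Fix an ordering of the places.
For $\chi$ as in \eqref{count3}, let $w_i$ be the first place
with degree in $I_i$ and conductor exponent $2$.
Let $\Sigma$ consist of $S$ and the remaining ramified places.
This attaches a configuration to $\chi$.

\begin{proposition} \label{regular}
Fix $(\chi_v)_{v \in S}$ and a pair $(T, k)$.
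The $\chi$ with these restrictions whose configuration is not regular for $(T, k)$
have density zero.
\end{proposition}

\begin{proof}
We count the images of these $\chi$ in $\mathcal{I}_n$.
Fix the indices and the degrees $e, e'$ of a pair $Q, Q' \in J$ that violates regularity.
Deleting the components at $Q$ and $Q'$ gives an element of $\mathcal{I}_{n-2e-2e'}$.
This element determines $\Sigma$ and $J_0$,
and leaves at most $p^{\#\Sigma}$ choices for $(\chi_v)_{v \in \Sigma}$.
For each choice, Proposition \ref{rare} and Markov's inequality show that
a proportion at most $\delta^2$ of the pairs $(Q, Q')$ violate regularity.
So there are at most $\delta^2 q^{2e+2e'}$ choices for $Q$, $Q'$ and the deleted components.
The total is $\ll n^2 p^{(\log n)^2} \delta^2\, \#\mathcal{I}_n = o(\#\mathcal{I}_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{counting} \eqref{count2}, we may fix $(\chi_v)_{v \in S}$.
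Let $\eta > 0$ and take the list of Proposition \ref{coset}.
After removing a set of density zero,
each $\chi$ has a configuration that is regular for this list.
The elements of $\chi + V$ ramified at all places of $J$
have the same conductor and the same configuration as $\chi$.
They form a proportion $1 - o(1)$ of the coset,
and these sets partition the remaining characters.
By Proposition \ref{coset}, Statement \eqref{main1} fails
for a proportion at most $\eta + o(1)$ of each of them.
Since $\eta$ is arbitrary, this proves \eqref{main1}.
Statement \eqref{main2} follows by Kato--Trihan.

Assume \eqref{main1} for $\chi$, and assume that $\chi$ is ramified at some $w \notin S$.
Then $A(K_{\chi})$ and $A(K)$ have the same rank.
So $\sigma P - P$ is torsion for $P \in A(K_{\chi})$ and $\sigma \in \Gal(K_{\chi}/K)$.
As $w$ is totally ramified, $\sigma P - P$ lies in the kernel of reduction above $w$.
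This kernel is torsion-free,
since the formal group is multiplicative and the characteristic is $p$.
Hence $P \in A(K)$, which proves \eqref{main3}.
\end{proof}

\section{\texorpdfstring{Torsors and $p$-extensions}{Torsors and p-extensions}}

\begin{proof}[Proof of Corollary \ref{cor}]
\eqref{cor1}
We may assume that $Y$ is a torsor.
For almost all $\chi$, we have $A(K_{\chi}) = A(K)$
and $\chi$ is ramified at a place $w \notin S$ with $Y(K_w) \ne \emptyset$.
Let $P \in Y(K_{\chi})$.
Then $\sigma \mapsto \sigma P - P$ is a homomorphism from $\Gal(K_{\chi}/K)$ to $A(K)$.
Its image is torsion and lies in the kernel of reduction above $w$.
So it is zero.

\eqref{cor2}
Let $\F_p \subset \Gamma$ be a central subgroup.
By induction, there is an extension $F_0/K$ with group $\Gamma/\F_p$,
split at $\Sigma_0$, such that $A(F_0) = A(K)$.
Since $H^2(G_K, \F_p) = 0$, the map $G_K \to \Gamma/\F_p$ lifts to
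$\rho \colon G_K \to \Gamma$.
By Artin--Schreier theory and weak approximation,
we may twist $\rho$ so that it is trivial at $\Sigma_0$.
Let $F_1$ be the field cut out by $\rho$.

The characters trivial at $\Sigma_0$ form a subgroup of finite index,
which has positive lower density.
Apply Theorem \ref{main} to the ordinary abelian variety $\Res_{F_1/K} A$.
We find such characters $\chi$, ramified at places of arbitrarily large degree,
with $A(F_1 K_{\chi}) = A(F_1)$.
If $\chi$ is ramified at a place where $\rho$ is unramified, then $\rho\chi$ is surjective.
Its field $F$ is contained in $F_1 K_{\chi}$ and satisfies $F \cap F_1 = F_0$.
Therefore $A(F) = A(F_0) = A(K)$.
\end{proof}

\begin{remark}
The proof gives no rate of convergence.
The assumption $p \ne 2$ is essential in Proposition \ref{tensor} \eqref{tensor2},
as one expects from the zeros that root numbers force on quadratic twists.
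The assumption that $A$ is ordinary is used from Proposition \ref{dict} on.
We do not know whether Theorem \ref{main} holds without it.
\end{remark}

\end{document}
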